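\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{define}[theo]{Definition}

\newcommand{\ep}{\varepsilon}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Eu}{\mathsf{E}}
\DeclareMathOperator{\dv}{div}

\title{Ricci-Flat Gravitational Instantons:\\ Volume Growth and Curvature Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study complete Ricci-flat four-manifolds with square integrable curvature, assuming neither special holonomy nor symmetry. If the volume grows like $r^d$, we prove that $d$ is $1$, $\frac43$, $2$, $3$ or $4$. When $d=3$ we prove that the curvature decays cubically, which is the sharp rate. On $\IR^4$, the only such metric with cubic volume growth is the Taub-NUT metric.
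\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the curvature decay of gravitational instantons with cubic volume growth, and finds all other possible orders of growth. By a {\em gravitational instanton} we mean a complete, connected, noncompact Ricci-flat four-manifold $(M,g)$ with $\int_M|\Rm|^2<\infty$. Fix $o\in M$, and set $r=\mathrm{dist}(o,\cdot)$ and $V(s)=\vol\, B(o,s)$. We say that $M$ has {\em volume growth of order $d$} if $C^{-1}s^d\leq V(s)\leq Cs^d$ for $s\geq1$.

Bando, Kasue and Nakajima \cite{BKN} proved that a gravitational instanton with $d=4$ is Asymptotically Locally Euclidean (ALE). For slower growth, Cheeger and Tian \cite{CT} proved that $|\Rm|=O(r^{-2})$. The structure theorems of Minerbe \cite{Min10}, Chen and Chen \cite{CC}, and Chen and Li \cite{CL}, however, all require faster than quadratic decay. For $d=3$, which includes the Asymptotically Locally Flat (ALF) spaces, Minerbe \cite{Min09} obtained cubic decay from the stronger hypothesis $\int r|\Rm|^2<\infty$. The Cheeger-Tian estimate allows this integral to diverge logarithmically, and so leaves the question of whether finite energy is enough.

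The answer is known in the presence of a complex structure. Sun and Zhang \cite{SZ} classified the ends of hyperk\"ahler gravitational instantons, whose orders of growth are $1,\frac43,2,3$ and $4$, and Li \cite{Li} treated the Hermitian case. Many gravitational instantons of cubic growth lie outside both classes, as Li and Sun \cite{LS} showed. To our knowledge, neither the decay rate nor the list of orders of growth has been determined for general Ricci-flat metrics.

The difficulty is visible in the Bochner inequality
$$\Delta|\Rm|\geq-C|\Rm|\cdot|\Rm|,\qquad \Delta=\dv\nabla.$$
Under quadratic decay the first factor on the right is an inverse square potential. The decay rate that the inequality yields depends on the size of this potential, which is the quantity to be estimated. When $d=4$, finite energy makes it small. When $d<4$, the function $r^{-2}$ is itself square integrable at infinity, and finite energy gives no such smallness.

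Cherkis, Larra\'in-Hubach and Stern \cite{CLS} met the same obstacle for Yang-Mills instantons on ALF spaces. They used the holonomy around the circle at infinity to eliminate the critical potential. The Kato-Yau inequality and a maximum principle then led to the sharp rate. We apply their idea to the Levi-Civita connections on $\Lambda^\pm T^*M$, which are instantons because $g$ is Einstein. Here the holonomy need not be generic, and no circle fibration is given in advance. We therefore pass to an asymptotic cone, where a collapsed circle becomes a Killing field $\xi$ and its infinitesimal holonomy becomes $\nabla\xi$. The two halves of $\nabla\xi$ satisfy elliptic equations with no potential at all. The Kato-Yau inequality supplies the margin needed to bound them at the vertex of the cone.

In Section~\ref{Sec:Growth} we use this bound to prove the following gap theorem.

\begin{theoremA}
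Let $M$ be a gravitational instanton such that, for some $a\leq b$ and $C>0$,
\begin{equation}\label{pinch}
C^{-1}\left(\frac ts\right)^a\leq\frac{V(t)}{V(s)}\leq C\left(\frac ts\right)^b,\qquad 1\leq s\leq t.
\end{equation}
Then $[a,b]$ contains one of the numbers $1,\frac43,2,3,4$. In particular, these are the only possible orders of volume growth.
\end{theoremA}

All five occur \cite{Hein,SZ}. The energy hypothesis is necessary: Hattori \cite{Hat} found hyperk\"ahler four-manifolds with growth of any order in $(3,4)$.

In Section~\ref{Sec:Decay} we obtain the decay rate.

\begin{theoremB}
If a gravitational instanton has cubic volume growth, then $|\nabla^j\Rm|=O(r^{-3-j})$ for every $j\geq0$.
\end{theoremB}

The Taub-NUT and Euclidean Schwarzschild metrics attain this rate. We impose no condition on the injectivity radius or on the holonomy at infinity. Thus the theorem includes ends like that of a Euclidean Kerr metric with irrational rotation angle, whose asymptotic cone is a half-plane.

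In Section~\ref{Sec:TN} we combine Theorem B with a result of \cite{CL}.

\begin{theoremC}
A gravitational instanton that is homeomorphic to $\IR^4$ and has cubic volume growth is isometric, up to scale, to the Taub-NUT space.
\end{theoremC}

We do not prove that every gravitational instanton has an order of growth, and we do not construct coordinates at infinity.

Our use of asymptotic cones and their local Killing fields follows Lott \cite{Lott} and Sun and Zhang \cite{SZ}. The Chern-Gauss-Bonnet argument on collapsed regions is adapted from \cite{CT}. The equation for $\nabla\xi$ is an instance of Kronheimer's reduction of circle invariant instantons to monopoles \cite{Kr}, and related divergence identities occur in the uniqueness theorem of Mars and Simon \cite{MS}. The final passage from $o(r^{-2})$ to $O(r^{-3})$ follows the ideas of \cite{BKN,Min09}.

\subsubsection*{A Perspective}
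The classification of hyperk\"ahler gravitational instantons had two parts. One classified the spaces with prescribed asymptotics, and the other derived those asymptotics from finite energy. The examples of Chen and Teo \cite{ChT} and of Li and Sun \cite{LS} indicate that the first part is much harder for general Ricci-flat metrics. Theorems A and B suggest that the second part changes less: dropping the complex structures produces no new order of growth, and no slower decay in the cubic case.

\section{Analytic Preliminaries: Asymptotic Cones}\label{Sec:Prelim}

Nonnegative Ricci curvature forces $b\geq1$ and $a\leq4$ in \eqref{pinch}. We may therefore assume throughout that
$$1<a\leq b<4.$$
Passing to a double cover, we also assume that $M$ is oriented. We write $f\lesssim h$ if $f\leq Ch$ with $C$ independent of the point and the scale, and $f\asymp h$ if $f\lesssim h\lesssim f$.

\begin{theo}[Cheeger-Tian \cite{CT}]
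There are $\ep_0,c>0$ such that, in a complete Ricci-flat four-manifold, $\int_{B(x,s)}|\Rm|^2\leq\ep_0$ implies $|\Rm|\leq cs^{-2}$ on $B(x,s/2)$.
\end{theo}

Elliptic estimates, applied after pulling back by the exponential map, then give
\begin{equation}\label{quad}
|\nabla^j\Rm|\lesssim r^{-2-j}.
\end{equation}
Mollifying $r$ in the same way gives a smooth function $\bar r$ with $|\bar r-r|\leq r/100$ and $|\nabla^j\bar r|\lesssim r^{1-j}$ outside a compact set.

\begin{lemma}\label{annuli}
For large $s$, any two points of $\{s\leq r\leq 2s\}$ are joined by a path of length at most $Cs$ in $\{s/C\leq r\leq Cs\}$.
\end{lemma}
\begin{proof}
This is a case of a result in \cite{Min09}. Suppose the points lie in different components of $\{s/\kappa<r<4s\}$, with $\kappa>4$. Each component contains a ball of radius $s/2$, of volume $\asymp V(s)$. Multiply the characteristic function of one component by a cutoff that rises from $0$ to $1$ on $\{s/\kappa\leq r\leq2s/\kappa\}$. Buser's $L^1$ Poincar\'e inequality on $B(o,4s)$ gives
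$$V(s)\lesssim\kappa V(2s/\kappa)\lesssim\kappa^{1-a}V(s),$$
which fails for a fixed large $\kappa$. The length bound follows by covering the annulus with a bounded number of small balls.
\end{proof}

An {\em asymptotic cone} $(Y,p,\nu)$ is a pointed measured Gromov-Hausdorff limit of $(M,R_i^{-2}g,o,\vol/V(R_i))$ with $R_i\to\infty$. It is not assumed to be a metric cone. We set $S=Y\setminus\{p\}$, keep the letter $r$ for the distance to $p$, and write $v(s)=\nu(B(p,s))$. Then $v$ satisfies \eqref{pinch} for all $0<s\leq t$. In particular,
\begin{equation}\label{sub4}
v(s)/s^4\to\infty\quad\text{as }s\to0.
\end{equation}
Lemma~\ref{annuli} holds on $S$ for every $s>0$. Hence $S$ is connected and has two ends, one at $p$ and one at infinity.

Away from $p$ the sequence collapses with bounded curvature. We collect the facts we need from the theory of Fukaya \cite{Fu87,Fu88} and Cheeger, Fukaya and Gromov \cite{CFG}. See also \cite{Lott,SZ} for the four-dimensional setting.

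\begin{proposition}\label{structure}
There is a small $\ep>0$, depending only on $M$, such that each asymptotic cone has the following properties after passing to a subsequence. Set $k=4-\dim Y\in\{1,2,3\}$.
\begin{enumerate}
\item[(i)] Let $x\in S$ and $s=r(x)$. The pullbacks of $R_i^{-2}g$ by exponential maps converge smoothly to a Ricci-flat metric on a nearly Euclidean ball $B(\tilde x,100\ep s)$, the {\em model} at $x$. The local fundamental pseudogroups, which act freely, converge to a closed local Lie group $\Gamma$ of orientation preserving isometries, and $B(x,10\ep s)=B(\tilde x,10\ep s)/\Gamma$. The Lie algebra $\fg$ of $\Gamma$ is a $k$-dimensional nilpotent algebra of Killing fields. Models at nearby points are related by local isometries preserving $\fg$.
\item[(ii)] Principal orbits have dimension $k$, and every orbit has positive dimension.
\item[(iii)] Locally $\nu=\rho\,d\vol_Y$, where $\rho=|\xi_1\wedge\dots\wedge\xi_k|$ for a suitable basis of $\fg$. Compactly supported invariant vector fields $Z$ satisfy $\int\dv Z\,d\nu=0$.
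\item[(iv)] Over compact subsets of $S$, the oriented frame bundles converge to a manifold with an $SO(4)$ action. For large $i$ they fiber equivariantly over it with connected fibers. Over the principal part of $S$, the manifolds themselves fiber with infranil fibers, whose affine holonomy group is the principal isotropy group of $\Gamma$.
\end{enumerate}
\end{proposition}

The second half of (ii) holds because the iterates of a short loop must move $\tilde x$ a definite distance; otherwise they would fix a center of mass. When $k\leq2$, the infranil fibers in (iv) are circles or orientable flat surfaces, so the principal isotropy group is trivial.

A tensor field on $S$ will mean a compatible family of invariant tensor fields on the models. The operators $\nabla,\Delta,\dv$ and the curvature $\Rm$ refer to the four-dimensional metric, and we identify four-forms with functions. We call $Y$ {\em flat} if its models are flat.

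The function $\bar r/R_i$ has a smooth limit $\bar r$ on $S$. It provides cutoffs $\psi_s$ that vanish for $r\leq s$, equal $1$ for $r\geq2s$, and satisfy $|\nabla^j\psi_s|\lesssim s^{-j}$. By Bishop-Gromov comparison, each ball $B_x:=B(x,\ep r(x))$ has measure $\asymp v(r(x))$, and a bounded number of these balls covers $\{s\leq r\leq2s\}$.

\begin{lemma}\label{haar}
Let $k\leq2$, $x\in S$ and $s=r(x)$. Let $m(x)$ be the Haar measure of $\{\gamma\in\Gamma:\mathrm{dist}(\gamma\tilde x,\tilde x)\leq\ep s\}$, normalized by the basis in (iii). Then $m(x)v(s)\asymp s^4$, and every invariant function $f\geq0$ satisfies
\begin{equation}\label{average}
\int_{B_x}f\,d\nu\lesssim\frac{v(s)}{s^4}\int_{B(\tilde x,2\ep s)}f\,d\vol.
\end{equation}
\end{lemma}
\begin{proof}
The elements counted by $m(x)$ map $B(\tilde x,\ep s)$ into $B(\tilde x,2\ep s)$. They also include every element that takes some point of $B(\tilde x,\ep s/2)$ into that same ball. The coarea formula for the orbit map gives
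$$m(x)\int_{B_x}f\,d\nu\leq\int_{B(\tilde x,2\ep s)}f\,d\vol,\qquad \vol\,B(\tilde x,\ep s/2)\leq m(x)\nu(B_x).$$
Both claims follow.
\end{proof}

\section{Holonomy of a Collapsed Circle}\label{Sec:Holonomy}

In this section we show that a cone is flat if it carries a sufficiently long Killing field near its vertex. Section~\ref{Sec:Equation} derives the equation for the holonomy, Section~\ref{Sec:First} bounds the holonomy, and Section~\ref{Sec:Flat} deduces flatness.

\subsection{The Holonomy Equation}\label{Sec:Equation}

Let $\xi$ be a nowhere vanishing Killing field on an oriented Ricci-flat four-manifold. We identify vectors with one-forms and set
$$N=|\xi|,\qquad F=d\xi=2\nabla\xi=F^++F^-,$$
where $*F^\pm=\pm F^\pm$. Since $\nabla_\xi-\mathcal L_\xi=\nabla\xi$ on vector fields, $F$ measures the infinitesimal holonomy along the orbits. With a suitable sign convention for the curvature, Killing's equation gives
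\begin{equation}\label{kostant}
\nabla_iF_{jk}=2R_{jkil}\xi^l.
\end{equation}
Thus $F$ is coclosed, and $F^\pm$ are closed.

\begin{lemma}\label{holeq}
Let $Z^\pm=-2N^{-2}\iota_\xi F^\pm$. Then $\nabla^i\nabla_iF^\pm=\nabla_{Z^\pm}F^\pm$.
\end{lemma}
\begin{proof}
The curvature is divergence free and equals $W^++W^-$. Hence \eqref{kostant} gives
$$\nabla_iF^+_{jk}=2W^+_{jkil}\xi^l,\qquad \nabla^i\nabla_iF^+_{jk}=W^+_{jkil}F^{+il}.$$
Set $\eta=\iota_\xi F^+$. Self-duality implies $F^+=2N^{-2}(\xi\wedge\eta)^+$. Therefore
$$\nabla^i\nabla_iF^+_{jk}=-4N^{-2}W^+_{jkil}\eta^i\xi^l=-2N^{-2}\eta^i\nabla_iF^+_{jk}.$$
Reversing the orientation gives the other sign.
\end{proof}

The curvature term of the Bochner formula has become a first order term. Moreover, the resulting operator has a divergence structure. Let $T=N^{-4}\iota_\xi{*F}$. From $d(N^2)=-\iota_\xi F$ we obtain
\begin{equation}\label{Ldef}
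L^\pm f:=N^{-2}(\Delta f-Z^\pm\cdot\nabla f)=\dv(N^{-2}\nabla f)\pm T\cdot\nabla f.
\end{equation}
If $\theta=N^{-2}\xi$, then $*T$ equals $\theta\wedge d\theta$ up to sign. Since $\iota_\xi d\theta=0$, the four-form $d\theta\wedge d\theta$ vanishes, and so
\begin{equation}\label{divT}
\dv T=0.
\end{equation}

We next recall the Kato-Yau inequality (\cite{CGH}, \cite[Sec.~4.3]{CLS}): a closed self-dual or anti-self-dual two-form $h$ satisfies $|\nabla h|^2\geq\frac32|\nabla|h||^2$.

\begin{coro}\label{subsol}
The function $u=|F^\pm|^{1/2}$ satisfies $L^\pm u\geq0$ wherever $u>0$.
\end{coro}
\begin{proof}
Put $f=|F^\pm|$ and $P=\Delta-Z^\pm\cdot\nabla$. By Lemma~\ref{holeq},
$$fPf=|\nabla F^\pm|^2-|\nabla f|^2\geq\tfrac12|\nabla f|^2.$$
Hence $Pf^{1/2}=\frac12f^{-3/2}\left(fPf-\frac12|\nabla f|^2\right)\geq0$.
\end{proof}

\subsection{First Bound}\label{Sec:First}

\begin{define}
Let $U\subset S$ be a connected punctured neighborhood of $p$, and let $\hat U\to U$ be a connected orbifold cover of degree one or two. An invariant section $\xi$ of $\fg$ over $\hat U$ is a {\em circle field} if, near $p$,
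\begin{equation}\label{long}
N=|\xi|\gtrsim v(r)/r^3.
\end{equation}
\end{define}

Integrals over $\hat U$ will be divided by the degree of the cover.

\begin{proposition}\label{firstbound}
A circle field satisfies $|\nabla\xi|\lesssim1$, $N\asymp1$ and $|\Rm|\lesssim r^{-1}$ near $p$. Moreover $v(s)\lesssim s^3$ for small $s$.
\end{proposition}
\begin{proof}
We first estimate the weight in \eqref{Ldef}, which may be far from constant on a ball. Let $s=r(x)$ be small, and let $X$ be the supremum of $N$ on $B(\tilde x,2\ep s)$. By \eqref{kostant} and \eqref{quad}, $|\nabla^2\xi|\lesssim s^{-2}N$. Integrating along geodesics shows that
\begin{equation}\label{transport}
N+s|\nabla\xi|\asymp X\quad\text{on }B(\tilde x,2\ep s).
\end{equation}
Where $N/X$ is small we thus have $|\nabla\xi|\gtrsim X/s$. As $\nabla\xi$ is skew, it has at least two singular values of this size. The set where $N/X$ is small is therefore covered by a bounded number of balls, on each of which two components of $\xi/X$ form a uniform submersion at scale $s$. Consequently
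$$\vol\left(\{N\leq t\}\cap B(\tilde x,2\ep s)\right)\lesssim(t/X)^2s^4\quad\text{for all }t>0.$$
Using \eqref{average} and \eqref{long}, we get
\begin{equation}\label{weight}
\int_{B_x}N^{-3}d\nu\lesssim\frac{v(s)}{X^2}\int_{cv(s)/s^3}^\infty\frac{dt}{t^2}\lesssim\frac{s^3}{X^2}.
\end{equation}

Now fix a small $s_0$, let $u=|F^\pm|^{1/2}$, and choose $A$ larger than the maximum of $u$ on $\{r=s_0\}$. Let $\phi$ be a smooth convex function on $[0,\infty)$ that vanishes on $[0,A]$, has $\phi''>0$ on $(A,\infty)$, and satisfies $\phi(t)\leq t$. Then $w=\phi(u)$ is smooth on $\{0<r\leq s_0\}$ and vanishes near $r=s_0$. By Corollary~\ref{subsol} and \eqref{divT},
\begin{equation}\label{flux}
\int_{r\leq s_0}\psi_sN^{-2}\phi''(u)|\nabla u|^2d\nu\leq\int w\left(\dv(N^{-2}\nabla\psi_s)\mp T\cdot\nabla\psi_s\right)d\nu.
\end{equation}
On a ball $B_x$ meeting the support of $\nabla\psi_s$, \eqref{transport} bounds $w$ by $C(X/s)^{1/2}$ and the term in parentheses by $CXs^{-2}N^{-3}$. By \eqref{weight} and \eqref{long}, this ball contributes at most
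$$C\left(\frac Xs\right)^{1/2}\frac X{s^2}\,\frac{s^3}{X^2}=C\left(\frac sX\right)^{1/2}\lesssim\left(\frac{s^4}{v(s)}\right)^{1/2}.$$
This tends to zero by \eqref{sub4}. (The ordinary Kato inequality would only show that it is bounded.) Letting $s\to0$ in \eqref{flux}, we find that $w$ is locally constant, and hence zero. Thus $|F^\pm|\leq A^2$, and $\nabla\xi$ is bounded.

By Lemma~\ref{annuli}, each point of $\hat U$ with $r\leq s_1$ is joined to a point with $r=s_1$ by a path of length at most $Cs_1$. Along this path $N$ changes by at most $C's_1$. By \eqref{long} and \eqref{sub4}, we can fix $s_1$ so small that $N\geq2C's_1$ on $\{r=s_1\}$. Hence $N\asymp1$ near $p$, and \eqref{long} gives $v(s)\lesssim s^3$.

Finally, interior estimates for the closed and coclosed form $F$ give $|\nabla F|\lesssim r^{-1}$. The tensors $W^\pm$ are determined by their contractions with any unit vector, so \eqref{kostant} gives $N|\Rm|\lesssim|\nabla F|\lesssim r^{-1}$.
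\end{proof}

\subsection{Flatness}\label{Sec:Flat}

On a Ricci-flat four-manifold the Euler form is $\Eu=\frac1{32\pi^2}|\Rm|^2d\vol$. Chern \cite{Chern} constructed a natural three-form $\Pi$ on the unit tangent bundle such that $d\Pi$ is the pullback of $-\Eu$, and
\begin{equation}\label{CGB}
\int_\Omega\Eu+\int_{\p\Omega}n^*\Pi=\chi(\Omega)
\end{equation}
for every smooth compact domain $\Omega$ with outward unit normal $n$. For any unit vector field $e$,
\begin{equation}\label{Pibound}
|e^*\Pi|\lesssim|\nabla e|^3+|\nabla e||\Rm|.
\end{equation}

\begin{theo}\label{flat}
If $Y$ has a circle field, then $Y$ is flat and $v(s)\asymp s^3$ for small $s$. In particular, $3\in[a,b]$.
\end{theo}
\begin{proof}
By Sard's theorem there is a compact interval $J$ of regular values of $\bar r$ on $S$, as close to $0$ as we wish. Let $\psi$ be a function of $\bar r$ that rises from $0$ to $1$ inside $J$, and let $n=\nabla\bar r/|\nabla\bar r|$. We use the same letters on $(M,R_i^{-2}g)$. For large $i$, the level sets of $\bar r/R_i$ over $J$ are regular and have uniformly bounded second fundamental forms. Averaging \eqref{CGB} over them gives
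$$\int_M(1-\psi)\Eu+\int_Md\psi\wedge n^*\Pi=\chi_i\in\IZ.$$
The first term tends to $\int_M\Eu$. The second is $O(V(R_i)/R_i^4)$ and tends to zero. Hence $\chi_i=\int_M\Eu$ for large $i$, and then
$$\int_M\psi\,\Eu=\int_Md\psi\wedge n^*\Pi$$
holds exactly. Divide by $V(R_i)/R_i^4$ and pass to the limit. Since $\Eu\geq0$,
\begin{equation}\label{tail}
\int_S\psi\,\Eu\,d\nu\leq\int_Sd\psi\wedge n^*\Pi\,d\nu.
\end{equation}

Let $e=\xi/N$. It is orthogonal to $n$, so $n\cos\tau+e\sin\tau$ is an invariant homotopy of unit fields. As $d\Pi$ is pulled back from the base, $n^*\Pi-e^*\Pi$ is the differential of an invariant two-form. We may therefore replace $n$ by $e$ in \eqref{tail}. Since $d(e^*\Pi)=-\Eu$, altering $\psi$ on a compact subset of $U$ now changes both sides by the same amount. We replace $\psi$ by $\psi_s$ and apply \eqref{Pibound} and Proposition~\ref{firstbound}:
$$\int_S\psi_s\,\Eu\,d\nu\lesssim\frac{v(s)}{s}\cdot\frac1s\lesssim s.$$
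Letting $s\to0$ shows that $Y$ is flat.

It remains to bound $v$ from below. Follow a minimizing geodesic from $x$ until it is at distance $\delta$ from $p$, and develop the flat models along it into $\IR^4$. Let $q$ be the image of its endpoint. Then $r(y)\leq\delta+|y-q|$ near $\tilde x$, with equality at $\tilde x$. Letting $\delta\to0$, we see that $f=r^2/2$ is semiconcave with $\nabla^2f\leq g$. Since $f$ is constant along the orbits of $\xi$, at almost every point near $p$ we have
$$\nabla^2f(e,e)=-N^{-2}\langle\nabla f,\nabla_\xi\xi\rangle\leq Cr.$$
The singular part of $\nabla^2f$ is nonpositive, so $\Delta f\leq3+Cr$ as distributions. Testing against functions of $r$ gives $sv'(s)\leq(3+Cs)v(s)$; the cutoff at $p$ contributes nothing because $v(s)\to0$. Thus $e^{-Cs}v(s)/s^3$ is nonincreasing, and $v(s)\gtrsim s^3$ for small $s$.
\end{proof}

\section{Volume Growth}\label{Sec:Growth}

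We now consider an arbitrary asymptotic cone. In each dimension we either find a circle field or show that $[a,b]$ contains $\frac43$ or $2$.

\subsection{Three-Dimensional Cones}

\begin{proposition}\label{three}
If $k=1$, then $Y$ has a circle field.
\end{proposition}
\begin{proof}
The condition $\nu=|\xi|\,d\vol_Y$ determines a generator $\xi$ of $\fg$ up to sign, so $\xi$ is defined on a cover of $S$ of degree at most two. It has no zeros, by Proposition~\ref{structure}(ii).

Let $s=r(x)$. The elements $\exp(t\xi)$ with $0\leq t\leq\ep s/N(x)$ move $\tilde x$ by at most $\ep s$. They are distinct. Otherwise $\xi$ would generate a circle action with a short orbit, and would vanish at the center of mass of that orbit. Hence $m(x)\gtrsim s/N(x)$, and Lemma~\ref{haar} gives \eqref{long}.
\end{proof}

\subsection{One-Dimensional Cones}

\begin{proposition}\label{one}
If $k=3$, then $[a,b]$ contains $\frac43$ or $2$.
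\end{proposition}
\begin{proof}
Having two ends, $S$ is the open interval $0<r<\infty$, and all orbits are principal. The models have the form $dr^2+g_r$, where $g_r$ is an invariant metric on $\IR^3$ or on the Heisenberg group. Its scalar curvature is $-\lambda^2/2$, where $\lambda$ is the structure constant in an adapted orthonormal frame, and $\lambda=0$ in the abelian case.

The second fundamental form $\mathrm{II}$ of the orbits solves the Riccati equation on all of $(0,\infty)$, so \eqref{quad} gives $|\mathrm{II}|\lesssim r^{-1}$. Its trace is $H=\rho'/\rho$, and hence $\rho\asymp v(r)/r$. The Riccati and Gauss equations give
\begin{equation}\label{concave}
\rho''/\rho=H^2-|\mathrm{II}|^2=-\lambda^2/2.
\end{equation}
Thus $\rho$ is concave, and $a\leq2$. We are done unless $b<2$.

In that case $\rho\to\infty$ and $\rho/r\to0$ as $r\to\infty$. So $\rho$ is not affine, and $\fg$ is the Heisenberg algebra. Let $\xi$ span its center and let $N=|\xi|$. Then $\lambda$ is a constant multiple of $N^2/\rho$. The Codazzi equation forces $\mathrm{II}(\xi,\cdot)$ to vanish on $\xi^\perp$, whence $|\nabla\xi|^2=2(N')^2+\frac12\lambda^2N^2$. The identity $\frac12\Delta N^2=|\nabla\xi|^2$ becomes
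$$(\rho N'/N)'=\rho\lambda^2/2=-\rho''.$$
Hence $\rho\,(\log(\rho N))'$ is constant. It is $O(\rho/r)$, so it is zero, and $\rho N$ is constant. Now \eqref{concave} reads $\rho''=-c\rho^{-5}$ with $c>0$. Since $\rho'\to0$ and $\rho\to\infty$, integration gives $(\rho')^2=\frac c2\rho^{-4}$. Therefore $\rho^3$ is affine, and $v(s)\asymp s^{4/3}$ for large $s$.
\end{proof}

\subsection{Two-Dimensional Cones}

Let $k=2$, so that $\fg$ is abelian. The {\em axis} is the set of points of $S$ where some nonzero element of $\fg$ vanishes.

The slice theorem describes $S$ locally. Off the axis, $S$ is the quotient of a disc by a finite group, so it may have cone points, mirrors and corners between mirrors. At a point of the axis, the isotropy algebra is one-dimensional by Proposition~\ref{structure}(ii). It rotates the three-dimensional slice about a line, and $S$ is locally a half-plane or a quarter-plane. Thus $S$ is a two-dimensional orbifold whose orbifold boundary is the axis.

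By \eqref{quad}, $S$ has curvature at least $-Cr^{-2}$ in the sense of Alexandrov. Hence \cite{BGP}
\begin{equation}\label{area}
\mathrm{Area}\,\{s\leq r\leq2s\}\lesssim s^2.
\end{equation}

\begin{proposition}\label{noaxis}
If the axis does not accumulate at $p$, then $[a,b]$ contains $\frac43$ or $2$.
\end{proposition}
\begin{proof}
Let $K$ and $\Delta_S$ be the Gauss curvature and Laplacian of $S$, and let $f=\log\rho$. Off the axis, O'Neill's formula for the scalar curvature gives
$$0\leq2K-2\Delta_Sf-|\nabla f|^2-|\mathrm{II}|^2,$$
where $\mathrm{II}$ is the second fundamental form of the orbits. Their mean curvature vector is $-\nabla f$, so $|\mathrm{II}|^2\geq\frac12|\nabla f|^2$ and
\begin{equation}\label{gauss}
\tfrac34|\nabla f|^2\leq K-\Delta_Sf.
\end{equation}

Fix $s_0$ such that $B(p,3s_0)$ misses the axis, and fix $x_0$ with $r(x_0)\ll s_0$. For small $s$, put $\psi=\psi_s(1-\psi_{s_0})$. For $t\in(0,1)$, let $D_t$ be the component of $\{\psi>t\}$ containing $x_0$. By Lemma~\ref{annuli} it contains $\{Cs\leq r\leq r(x_0)\}$. When $t$ is a regular value, $D_t$ has orbifold Euler characteristic at most $1$. Thus \eqref{gauss} and the Gauss-Bonnet theorem give
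$$\frac34\int_{D_t}|\nabla f|^2dA\leq2\pi+\int_{\p D_t}\left(\frac{|\nabla^2\psi|}{|\nabla\psi|}+|\nabla f|\right).$$
Set $w(y)=\sup\{t:y\in D_t\}$, with $w(y)=0$ if there is no such $t$. Then $w=t$ on $\p D_t$. Multiplying by $2t$ and using the coarea formula, we obtain
$$\frac34\int w^2|\nabla f|^2dA\leq2\pi+2\int|\nabla^2\psi|\,dA+2\int w|\nabla f||\nabla\psi|\,dA.$$
By \eqref{area} and Cauchy-Schwarz, the left side is bounded independently of $s$. So $\int|\nabla f|^2dA$ is finite near $p$.

Let $Y'$ be a tangent cone of $Y$ at $p$. It is again an asymptotic cone of $M$, and its models are limits of rescaled models of $Y$. Its Killing algebra contains the limit of $\fg$. If $\dim Y'=1$, Proposition~\ref{one} applies.

Otherwise the Killing algebras converge. Then $\nabla f$ converges uniformly near each principal point of $Y'$, and areas of balls converge as well \cite{BGP}. The Dirichlet integral is scale invariant, and its value on small annuli tends to zero. Hence $\rho$ is constant on $Y'$. By \eqref{area}, the volume function of $Y'$ is at most $Cs^2$ for all $s>0$. Letting $s\to\infty$ and $s\to0$ gives $a\leq2\leq b$.
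\end{proof}

To treat the remaining case we need some control of the topology of $S$.

\begin{lemma}\label{nocover}
No connected orbifold double cover of $S$ is trivial outside a compact subset of $S$.
\end{lemma}
\begin{proof}
Such a cover induces an $SO(4)$-equivariant double cover of the limit of the frame bundles. Pull it back by the fibration in Proposition~\ref{structure}(iv), over a large compact set, and divide by the free action of $SO(4)$. The result is a double cover of a region of $M$. It is connected because the fibers are connected, and it is trivial near the boundary of the region. It therefore extends to a connected double cover of $M$ that is trivial outside a compact set. This cover has at least two ends. By the Cheeger-Gromoll splitting theorem it has linear volume growth, contrary to $a>1$.
\end{proof}

\begin{lemma}\label{halfdisc}
Suppose that the axis accumulates at $p$. Then some punctured neighborhood $U$ of $p$ has a cover $\hat U$ of degree at most two with the following properties. It is a half-disc, punctured at $p$ and bounded by two rays of the axis. Lemma~\ref{annuli} holds on it for small $s$, and $\fg$ is a trivial local system on it.
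\end{lemma}
\begin{proof}
Let $\Sigma$ be the surface underlying $S$. Its boundary consists of the axis and the mirrors. By Lemma~\ref{nocover}, the map $H^1_c(\Sigma;\IZ_2)\to H^1(\Sigma;\IZ_2)$ is zero. Since $\Sigma$ has two ends,
$$H_1(\Sigma,\p\Sigma;\IZ_2)\cong H^1_c(\Sigma;\IZ_2)=\IZ_2.$$
So $\Sigma$ has at most two boundary components and finitely generated homology. It is therefore a compact surface with two points removed. As the axis accumulates at $p$, the end at $p$ is a half-disc bounded by two rays.

The mirror locus has no compact component, since doubling along one would contradict Lemma~\ref{nocover}. Hence, near $p$, each ray lies entirely in the axis or entirely in the mirror locus, and at least one lies in the axis. If both do, take $\hat U=U$. Otherwise double $U$ along the mirror ray. That ray meets every small sphere about $p$, so Lemma~\ref{annuli} passes to $\hat U$.

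The interior of $\hat U$ is a disc with cone points. It remains to show that their isotropy groups act trivially on $\fg$. A nontrivial element $h$ of such a group rotates the slice by a nonzero angle, because the principal isotropy is trivial. It preserves orientation, so it also acts by a rotation on the tangent plane of the orbit, which is $\fg$. If this rotation were nontrivial, $h$ would have a nondegenerate fixed point. The elements of the fundamental pseudogroups converging to $h$ would then have fixed points too, which is impossible. Thus $\fg$ is trivial over the interior. Its sections extend across the axis, whose complement is connected in each model.
\end{proof}

\begin{proposition}\label{axis}
If the axis accumulates at $p$, then $Y$ has a circle field.
\end{proposition}
\begin{proof}
Let $\zeta,\zeta'\in\fg$ be nonzero fields vanishing on the two boundary rays of $\hat U$. By \eqref{kostant}, $|\nabla\zeta|$ is constant along the first ray. This ray meets every small sphere about $p$. Applying \eqref{transport} along the paths of Lemma~\ref{annuli}, we get $|\zeta|\lesssim r$ near $p$. Likewise $|\zeta'|\lesssim r$.

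If $\zeta$ and $\zeta'$ were independent, we would have $\rho\lesssim r^2$. Then \eqref{area} would give $v(s)\lesssim s^4$, contradicting \eqref{sub4}. Hence the only elements of $\fg$ with a zero in $\hat U$ are the multiples of $\zeta$.

Choose $\xi\in\fg$ independent of $\zeta$, and let $s=r(x)$ be small. For a small constant $c$, the elements
$$\exp(\sigma\zeta+t\xi),\qquad0\leq\sigma\leq c,\quad0\leq t\leq cs/N(x),$$
move $\tilde x$ by at most $\ep s$. Suppose two of them coincide. The difference $\sigma'\zeta+t'\xi$ of their generators then has a periodic flow with a short orbit, so it vanishes at the center of mass of that orbit. This forces $t'=0$. At that zero, $\exp(\sigma'\zeta)$ is a rotation by an angle comparable to $|\sigma'|\leq c$, so $\sigma'=0$ if $c$ is small. The elements are therefore distinct. Thus $m(x)\gtrsim s/N(x)$, and Lemma~\ref{haar} gives \eqref{long}.
\end{proof}

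Combining Propositions \ref{three}, \ref{one}, \ref{noaxis} and \ref{axis} with Theorem~\ref{flat} yields the following result, which contains Theorem A.

\begin{theo}\label{gap}
If \eqref{pinch} holds with $1<a\leq b<4$, then $[a,b]$ contains $\frac43$, $2$ or $3$. If moreover $a>2$, then every asymptotic cone is flat, and $r^2|\Rm|\to0$ at infinity.
\end{theo}
\begin{proof}
Only the last assertion needs comment. If $r^2|\Rm|\geq c>0$ at points $x_i\to\infty$, then $R_i=r(x_i)$ produces an asymptotic cone with a nonflat model.
\end{proof}

\section{Cubic Curvature Decay}\label{Sec:Decay}

From now on $M$ has cubic volume growth. By Theorem~\ref{gap}, the potential in the Bochner inequality is $o(r^{-2})$, and we can compare the curvature with Green potentials. Let $G$ be the minimal positive Green's function of $M$. For $\alpha>0$, set
$$h_\alpha(x)=\int_MG(x,y)(1+r(y))^{-2-\alpha}dy,$$
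so that $\Delta h_\alpha=-(1+r)^{-2-\alpha}$.

\begin{lemma}\label{barrier}
For large $r$, $h_\alpha\asymp r^{-\alpha}$ if $0<\alpha<1$, and $h_\alpha\asymp r^{-1}$ if $\alpha>1$.
\end{lemma}
\begin{proof}
The estimate of Li and Yau \cite{LY} states that
$$G(x,y)\asymp\int_{\mathrm{dist}(x,y)}^\infty\frac{t\,dt}{\vol\,B(x,t)}.$$
Let $s=r(x)$. For $t\geq s/2$ we have $\vol\,B(x,t)\asymp t^3$. Hence $G(x,y)\asymp\mathrm{dist}(x,y)^{-1}$ outside $B(x,s/2)$, and Fubini's theorem gives $\int_{B(x,s/2)}G(x,y)dy\lesssim s^2$. Summing over dyadic annuli proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem B]
On an Einstein four-manifold, the refined Kato inequality gives $|\nabla W^\pm|^2\geq\frac53|\nabla|W^\pm||^2$ \cite{CGH}. Together with the Bochner formula, it shows that $u=|W^\pm|^{1/3}$ satisfies
\begin{equation}\label{weyl}
\Delta u\geq-C_0|\Rm|u\quad\text{where }u>0.
\end{equation}
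By Theorem~\ref{gap} and Lemma~\ref{barrier}, there is $R$ such that $\Delta h_\alpha<-C_0|\R m|h_\alpha$ on $\{r\geq R\}$ for both $\alpha=\frac12$ and $\alpha=\frac56$.

Choose $A$ with $u\leq Ah_{5/6}$ on $\{r=R\}$, and let $h=Ah_{5/6}+\delta h_{1/2}$ with $\delta>0$. Since $u=O(r^{-2/3})$, the ratio $u/h$ tends to zero at infinity. Suppose its maximum $\beta$ on $\{r\geq R\}$ exceeds $1$. Then $u-\beta h$ has an interior maximum equal to zero, at which
$$0\geq\Delta(u-\beta h)>-C_0|\Rm|(u-\beta h)=0.$$
This is impossible, so $u\leq h$. Letting $\delta\to0$ and using both signs gives $|\Rm|\lesssim r^{-5/2}$.

Now \eqref{weyl} gives $\Delta u\geq-Cr^{-10/3}$. For large $A'$, the function $u-A'h_{4/3}$ is subharmonic on $\{r>R,\ u>0\}$, is negative on $\{r=R\}$, and tends to zero at infinity. Hence $u\leq A'h_{4/3}\lesssim r^{-1}$, and $|\Rm|\lesssim r^{-3}$.

Finally, pull back by the exponential map to balls of radius $\ep r$. Interior estimates for the equation $\nabla^*\nabla\Rm=\Rm*\Rm$ give the bounds on the derivatives.
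\end{proof}

\section{Uniqueness of the Taub-NUT Metric}\label{Sec:TN}

By Theorem B, $M$ has asymptotically nonnegative curvature. It therefore has a unique asymptotic cone, which is a metric cone with vertex $p$ \cite{Kasue,MNO}. Chen and Li \cite{CL} proved the following. Suppose a complete Ricci-flat manifold is homeomorphic to $\IR^4$ and satisfies $|\Rm|\leq r^{-2}\kappa(r)$, with $\kappa$ nonincreasing and $\int^\infty\kappa(t)\,dt/t<\infty$. If its asymptotic cone is not a half-plane, then it is Euclidean or Taub-NUT. Euclidean space does not have cubic growth, so Theorem C follows from the next proposition.

\begin{proposition}
If $M$ has cubic volume growth and is simply connected at infinity, then its asymptotic cone is three-dimensional.
\end{proposition}
\begin{proof}
By Theorem B and Hessian comparison, $\nabla^2r\leq(1+o(1))g/r$ in the barrier sense. Because the asymptotic cone is a metric cone, the gradient of the semiconcave function $r$ has norm $1-o(1)$. Let $\Phi_t$ be its gradient flow; see \cite{Pet} for the properties used here. There is $R_0$ such that, on $\{r\geq R\}$ with $R\geq R_0$, the flow has speed at most $1$, increases $r$ at rate at least $\frac9{10}$, and stretches lengths by at most a factor $(1+t/R)^{5/4}$.

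Let $\gamma$ be a loop of length at most $R$ in $\{r\geq R\}$. When $R$ is large, $\gamma$ bounds a Lipschitz disc $D$ in $\{r\geq R_0\}$. It then also bounds the union of $\Phi_t(D)$ and the cylinder swept out by $\gamma$ up to time $t$. The integral of $|\Rm|$ over $\Phi_t(D)$ is $O(t^{-3}t^{5/2})$, which tends to zero. The integral over the cylinder is at most
$$C\int_0^\infty(R+t)^{-3}R\,(1+t/R)^{5/4}dt\lesssim R^{-1}.$$
Hence the holonomy of $\gamma$ is within $C/R$ of the identity.

It follows that, in the flat models of the cone, $\Gamma$ consists of translations. In particular there is no axis. Since $a=b=3$, Propositions \ref{one} and \ref{noaxis} exclude $k=3$ and $k=2$. Thus $k=1$.
\end{proof}

We close by illustrating Section~\ref{Sec:Holonomy} with a Gibbons-Hawking metric $H\,dx^2+H^{-1}(d\tau+\omega)^2$ and the field $\xi=\p_\tau$. One of $F^\pm$ vanishes, and the other has norm proportional to $H^{-2}|\nabla H|$, where the gradient is Euclidean. Corollary~\ref{subsol} reduces to the classical fact that $|\nabla H|^{1/2}$ is subharmonic when $H$ is harmonic on a domain in $\IR^3$.

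Now take $H=1+\frac1{2|x|}$, and divide the resulting Taub-NUT space by cyclic groups of increasing order. The limit is not flat. Its holonomy $\nabla\xi$ is bounded, but $N\asymp r$ and $v(s)\asymp s^4$ near the vertex. Thus the conclusion of Theorem~\ref{flat} fails for collapsed limits that do not satisfy \eqref{sub4}.

\end{document}
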